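\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\title{Inverse Spectral Analysis for the Free Oscillations\\ of a Solid Planet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a spherically symmetric, isotropic, self-gravitating elastic ball
of known radius and mass. We prove that its toroidal and spheroidal
eigenfrequencies, labelled by the angular momentum, determine the density and
both Lam\'e parameters. The result is global, allows jumps across unknown
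interfaces, and needs no Herglotz condition.
\end{abstract}

\section{Introduction}

The free oscillations of a homogeneous elastic ball were computed by
Lamb~\cite{Lamb} in 1882. They split into toroidal and spheroidal modes, and
each mode carries an angular momentum $\ell$. Alterman, Jarosch and
Pekeris~\cite{AJP} computed the modes of radially varying, self-gravitating
models. The eigenfrequencies of the Earth have been measured since 1960, and
they are a main input for reference models such as~\cite{PREM}. Backus and
Gilbert~\cite{BG} formulated the inverse problem and showed that finitely many
data leave an infinite-dimensional family of models. This raises the following
question. Do all the eigenfrequencies together determine the density and the
two elastic moduli? We answer it for solid bodies.

\medskip\noindent
The uniqueness results that we know of concern scalar equations or use
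additional data. Hald~\cite{Hald1,Hald2} recovered the upper mantle from
toroidal spectra when the lower mantle is known. High-frequency asymptotics
relate eigenfrequencies to travel times~\cite{BL}. At leading order this gives
a wave speed $c$ under the Herglotz condition $(r/c)'>0$, which excludes
low-velocity zones. De Hoop, Ilmavirta and Katsnelson~\cite{DIK1,DIK2,DIK3}
ruled out isospectral deformations for scalar wave equations, under the
Herglotz condition and assumptions on the periodic rays. The coupled system was
treated in flat geometry by Beals, Henkin and Novikova~\cite{BHN}, with boundary
measurements as data. To our knowledge, the question above was open even for
smooth coefficients and without gravity.

\medskip\noindent
Let $B$ be the unit ball of $\R^3$ and $r=|x|$. A \emph{model} is a triple
$(\rho,\lambda,\mu)$ of real functions of $r$ with the following properties.
\begin{itemize}
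\item There is a finite partition of $[0,1]$ into intervals, on each of which
the three functions are smooth up to the endpoints.
\item Near $r=0$ they are smooth functions of $r^2$.
\item $\rho$, $\mu$ and $3\lambda+2\mu$ have a positive lower bound.
\end{itemize}
Values at the interfaces are ignored. Fix the gravitational constant $G\geq0$.
The equilibrium potential $\phi_0$ and its perturbation $\Phi$ by a displacement
$u$ are the decaying solutions in $\R^3$ of
\[
\Delta\phi_0=4\pi G\rho\,,\qquad \Delta\Phi=-4\pi G\dv(\rho u)\,,
\]
where $\rho=0$ outside $B$. With $e(u)$ the strain tensor, the energy of
$u\in H^1(B)^3$ is \cite[Chapters~4 and~8]{DT}
\begin{equation}\label{eq:form}
\begin{aligned}
\mathcal E(u)={}&\int_B\bigl[\lambda(\dv u)^2+2\mu|e(u)|^2\bigr]dx\\
&+\int_B\rho\bigl[u\cdot\nabla\Phi+u\cdot(\nabla^2\phi_0)u
+\nabla\phi_0\cdot\bigl((u\cdot\nabla)u-u\dv u\bigr)\bigr]dx\,.
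\end{aligned}
\end{equation}
The second integral is $O(\|u\|_{L^2}\|u\|_{H^1})$. By Korn's inequality,
$\mathcal E$ therefore defines a self-adjoint operator $H$ in
$L^2(B,\rho\,dx)^3$ with compact resolvent. The surface is traction-free, and
the eigenvalues $z=\omega^2$ are the squared frequencies.

\medskip\noindent
Let $Y$ be a normalized real spherical harmonic of degree $\ell$, and let
$\nabla_1$ be the gradient on the unit sphere. The operator $H$ is reduced by
the spaces of toroidal and of spheroidal fields,
\[
u=W(r)\,e_r\times\nabla_1Y\,,\qquad u=U(r)\,Ye_r+V(r)\,\nabla_1Y\,.
\]
We denote its eigenvalues on these spaces by $z^T_{\ell,n}$ and $z^S_{\ell,n}$,
$n\geq0$, in nondecreasing order and with multiplicity. Objects attached to a
second model carry a tilde.

\begin{thm}\label{thm:main}
Let two models have the same mass $\int_B\rho\,dx$. Assume that, for some $\ell_0$,
\begin{equation}\label{eq:hyp}
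z^T_{\ell,n}=\tilde z^T_{\ell,n}\,,\qquad z^S_{\ell,n}=\tilde z^S_{\ell,n}
\qquad\text{for all }\ell\geq\ell_0\text{ and }n\geq0\,.
\end{equation}
Then $\rho=\tilde\rho$, $\lambda=\tilde\lambda$ and $\mu=\tilde\mu$.
\end{thm}

\noindent
For deformations, the labels are not needed.

\begin{cor}\label{cor:rigid}
Let $(\rho_t,\lambda_t,\mu_t)$, $0\leq t\leq1$, be a family of models of equal
mass that is continuous in $L^1(B)^3$. Assume that $\rho_t$, $\mu_t$ and
$3\lambda_t+2\mu_t$ have positive upper and lower bounds independent of $t$. If
the spectrum of $H_t$, as a set, does not depend on $t$, then the family is
constant.
\end{cor}

\medskip\noindent
Our starting point is the idea used by Gobin, Gr\'ebert, Helffer and Nicoleau
for the MIT bag model~\cite{GGHN3} and in \cite{GGHN1,GGHN2}, after
Carlson--Shubin~\cite{CS} and Rundell--Sacks~\cite{RS}. Spectra for different
angular momenta can replace the norming constants, because interpolation turns
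the discrete data into an identity that also involves the solution singular at
the origin. In~\cite{GGHN3} this is done at the zero potential, by a
Kneser--Sommerfeld formula in the spectral parameter. We interpolate in $\ell$
instead, so that no explicit reference model is required. Complex angular
momenta go back to Regge~\cite{Regge}. They were used for scalar uniqueness
problems in \cite{Ramm,DN}, and \cite{GGHN1} recovers a scalar radial potential
from infinitely many angular momenta.

\medskip\noindent
The difficulty here is that the spheroidal modes solve a system of order six,
of which the spectrum gives only one determinant. We continue this determinant
to the unphysical value $\ell=-1$, where it factorizes. One factor is the
surface traction of the \emph{singular} solution of the scalar equation for
purely radial oscillations. It supplies the missing norming constants of that
equation.

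\medskip\noindent
Section~2 defines the characteristic functions for complex $\ell$ and proves the
factorization. Section~3 shows that the data determine these functions up to
factors independent of $z$. We recover $\rho$ and $\mu$ in Section~4, and
$\lambda$ in Section~5.

\section{Eigenvalue analysis for a fixed angular momentum}

\subsection{The radial systems}

We write $s=\log r$, denote $d/ds=r\,d/dr$ by a dot, and set
\[
L=\ell(\ell+1)\,,\qquad \beta=\lambda+2\mu\,,\qquad
\gamma=\frac{\mu(3\lambda+2\mu)}{\beta}\,,\qquad g=\phi_0'\,.
\]
The function $g/r$ is bounded, and is a smooth function of $r^2$ near $0$.

\medskip\noindent
On toroidal fields the gravitational energy vanishes. Up to the common factor
$L$, the energy and the squared norm are
\[
\int_0^1\mu\bigl[(\dot W-W)^2+(L-2)W^2\bigr]dr\,,\qquad
\|W\|^2:=\int_0^1\rho W^2r^2\,dr\,.
\]
The eigenvalue equation is
\begin{equation}\label{eq:T}
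\dot W=W+T/\mu\,,\qquad \dot T=-2T+\mu(L-2)W-z\rho r^2W\,,
\end{equation}
with the boundary condition $T=0$ at $r=1$.

\medskip\noindent
On spheroidal fields we write the potential as $\Phi(r)Y$. The squared norm is
$\int_0^1\rho(U^2+LV^2)r^2dr$, and the energy is
\begin{equation}\label{eq:ES}
\begin{aligned}
\int_0^1\bigl[&\lambda(\dot U+2U-LV)^2+2\mu\dot U^2+\mu(2U-LV)^2\\
&+\mu L(\dot V-V+U)^2+\mu L(L-2)V^2\bigr]dr\\
+\int_0^1&\rho\Bigl[U\Phi'+\frac{LV\Phi}{r}+4\pi G\rho U^2
+\frac gr\,(2LUV-4U^2)\Bigr]r^2dr\,.
\end{aligned}
\end{equation}
Put $F=\Phi/r$ and $Q=\Phi'+4\pi G\rho U$. The Euler--Lagrange equations and
Poisson's equation form the classical system (see \cite[Chapter~8]{DT})
\begin{equation}\label{eq:S}
\left\{
\begin{aligned}
\dot U&=\beta^{-1}\bigl(R-\lambda(2U-LV)\bigr)\,,\\
\dot V&=V-U+S/\mu\,,\\
\dot R&=(1-4\mu/\beta)R+2\gamma(2U-LV)+LS\\
&\qquad+\rho r^2(Q-zU)+\rho gr(LV-4U)\,,\\
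\dot S&=-2S-(\lambda/\beta)R-\gamma(2U-LV)+\mu(L-2)V\\
&\qquad+\rho r^2(F-zV)+\rho grU\,,\\
\dot F&=Q-F-4\pi G\rho U\,,\\
\dot Q&=LF-2Q+4\pi G\rho LV\,.
\end{aligned}\right.
\end{equation}
Here $R/r$, $S/r$ and $T/r$ are the tractions. All unknowns in \eqref{eq:T} and
\eqref{eq:S} are continuous across the interfaces. The boundary conditions for
\eqref{eq:S} are
\begin{equation}\label{eq:BC}
R=0\,,\qquad S=0\,,\qquad Q+(\ell+1)F=0\qquad\text{at }r=1\,.
\end{equation}
The last one matches $\Phi$ with a multiple of $r^{-\ell-1}$ outside the ball.

\subsection{Regular solutions for complex $\ell$}

From now on $\ell$ and $z$ are complex. Both systems have the form $\dot X=AX$
in $\C^{2d}$, with $d=1$ for \eqref{eq:T} and $d=3$ for \eqref{eq:S}. The matrix
$A$ is polynomial in $(L,z)$, so it is invariant under $\ell\mapsto-\ell-1$.
Near the center it is a smooth function of $r^2$, with Taylor series
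$\sum_jA_jr^{2j}$, and $A_0$ does not depend on $z$.

The eigenvalues of $A_0$ are the elements of the lists $\Sigma(\ell)$ and
$\Sigma(-\ell-1)$, where
\begin{equation}\label{eq:exp}
\Sigma(\ell)=(\ell)\quad\text{if }d=1\,,\qquad
\Sigma(\ell)=(\ell-1,\ell-1,\ell+1)\quad\text{if }d=3\,.
\end{equation}
For $d=1$ this is immediate. For $d=3$ the matrix $A_0$ is block triangular, and
its $(F,Q)$ block has the eigenvalues $\ell-1$ and $-\ell-2$. The other block
describes the static Lam\'e system with constant coefficients. If $h$ is a solid
harmonic of degree $\ell$ or $-\ell-1$, that system is solved by $\nabla h$ and
by a combination of $r^2\nabla h$ and $hx$. This gives the exponents $\ell\pm1$,
$-\ell$ and $-\ell-2$ for large integers $\ell$, hence for all $\ell$.

Let $\sigma(\ell)$ be the sum of the list $\Sigma(\ell)$, and let
$\Omega=\C\setminus(\frac12+\Z)$. For $\ell\in\Omega$, no element of
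$\Sigma(\ell)$ is congruent modulo $2$ to an element of $\Sigma(-\ell-1)$.

\begin{lemma}\label{lem:reg}
Let $\ell\in\Omega$ and $z\in\C$. Every solution has an asymptotic expansion at
$r=0$ in terms $r^\alpha(\log r)^i$. Those for which all exponents lie in
$\Sigma(\ell)+2\Z$ form a space $\mathcal R(\ell,z)$ of dimension $d$. A nonzero
element of this space has its leading exponent in $\Sigma(\ell)$. The space of
all solutions is $\mathcal R(\ell,z)\oplus\mathcal R(-\ell-1,z)$.

There is a nowhere vanishing polynomial $\Xi_0:\C\to\Lambda^d\C^{2d}$ with the
following property. Locally in $\ell\in\Omega$, the space $\mathcal R(\ell,z)$
has a basis that is holomorphic in $\ell$, entire in $z$, and satisfies
\begin{equation}\label{eq:Xi}
\Xi:=X^1\wedge\dots\wedge X^d=r^{\sigma(\ell)}\bigl(\Xi_0(\ell)+o(1)\bigr)\,,
\qquad r\to0\,.
\end{equation}
\end{lemma}

\begin{proof}
The generalized eigenspaces of $A_0$ are holomorphic in $\ell\in\Omega$. Let
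$E(\ell)$ be the sum of those associated with $\Sigma(\ell)$. It is the range of
the polynomial matrix $\prod_{\alpha\in\Sigma(-\ell-1)}(A_0-\alpha)$. After
removing common factors, we see that the line $\Lambda^dE(\ell)$ is spanned by a
nowhere vanishing polynomial $\Xi_0(\ell)$. Choose locally a holomorphic basis
of $E(\ell)$, made of generalized eigenvectors, whose exterior product is
$\Xi_0$.

Let $v$ be a basis vector, with eigenvalue $\alpha$. We look for a formal
solution $\sum_je^{(\alpha+2j)s}X_j(s)$ with polynomials $X_j$, starting from
$X_0=e^{s(A_0-\alpha)}v$. The recursion is
\[
(\partial_s+\alpha+2j-A_0)X_j=\sum_{i=1}^jA_iX_{j-i}\,,\qquad j\geq1\,.
\]
On polynomials with values in a generalized eigenspace, the operator on the left
is invertible, with one exception. If $d=3$, $\alpha=\ell-1$ and $j=1$, it
equals $\partial_s$ on the eigenline of $\ell+1$. There we take the primitive
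vanishing at $s=0$. The $X_j$ are then holomorphic in $(\ell,z)$.

Truncate the series at $j=J$, where $c=\re\alpha+2J+1$ exceeds the real parts of
all eigenvalues of $A_0$. The truncated sum solves the system up to an error
$f=O(e^{cs})$. We correct it by the solution $Z=O(e^{cs})$ of
\[
Z(s)=\int_{-\infty}^se^{(s-s')A_0}\bigl((A-A_0)Z-f\bigr)(s')\,ds'\,.
\]
Since $A-A_0=O(e^{2s})$, the Volterra series converges locally uniformly in
$(\ell,z)$. The homogeneous equation shows that a solution of the system which
is $O(e^{cs})$ vanishes. So the corrected solution is independent of $J$ and has
the full expansion.

The nilpotent part of $A_0$ has trace zero on $E(\ell)$, which gives
\eqref{eq:Xi}. The solutions constructed for $\ell$ and for $-\ell-1$ have
independent leading terms, so together they form a basis. The remaining
assertions follow, because the two classes of exponents differ modulo $2$.
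\end{proof}

\subsection{The characteristic functions}

For $d=1$ we take $\Xi_0=(1,(\ell-1)\mu(0))$. Then $\Xi=(W_\ell,T_\ell)$ is the
regular solution with $W_\ell\sim r^\ell$, and we set
\[
D_T(\ell,z)=T_\ell(1,z)\,.
\]
For $d=3$, let $\mathcal B(z)$ be the $3\times3$ matrix obtained by applying the
three linear forms in \eqref{eq:BC} to $X^1,X^2,X^3$, and set
\[
D_S(\ell,z)=\det\mathcal B(z)\,.
\]
This is a linear function of the value of $\Xi$ at $r=1$, so it does not depend
on the local basis. Both $D_T$ and $D_S$ are holomorphic on $\Omega\times\C$.

\begin{lemma}\label{lem:zeros}
For an integer $\ell\geq2$, the zeros of $D_T(\ell,\cdot)$ and $D_S(\ell,\cdot)$,
counted with their orders, are the $z^T_{\ell,n}$ and the $z^S_{\ell,n}$
respectively.
\end{lemma}

\begin{proof}
We treat $D_S$; the argument for $D_T$ is the same. If $u$ and $\Phi$ are in
$H^1(B)$, then $X\in L^2(r^2dr)$. This excludes a nonzero component in
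$\mathcal R(-\ell-1,z)$, whose leading exponent is at most $-2$. Conversely, a
regular solution has finite energy. If it satisfies \eqref{eq:BC}, it is a weak
solution, since fields vanishing near the origin are dense in $H^1(B)^3$. If its
displacement is zero, then so is $\Phi$, and the solution is trivial. Thus the
eigenspace at $z_0$ is isomorphic to $\ker\mathcal B(z_0)$.

Suppose that the order of $\det\mathcal B$ at $z_0$ exceeds the dimension of this
kernel. Then there are vectors $c_0\neq0$ and $c_1$ with
\[
\mathcal B(z_0)c_0=0\,,\qquad \mathcal B(z_0)c_1+\mathcal B'(z_0)c_0=0\,.
\]
Let $\mathbf X=(X^1,X^2,X^3)$. The displacements $u_0$ and $u_1$ of
$\mathbf Xc_0$ and $\mathbf Xc_1+\partial_z\mathbf Xc_0$ at $z_0$ satisfy
$(H-z_0)u_0=0$ and $(H-z_0)u_1=u_0\neq0$. This contradicts self-adjointness.
\end{proof}

\subsection{The cases $\ell=0$ and $\ell=-1$}

For these two values $L=0$. If moreover $Q=0$, then $(U,R)$ solves
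\begin{equation}\label{eq:P}
\begin{aligned}
\dot U&=\beta^{-1}(R-2\lambda U)\,,\\
\dot R&=(1-4\mu/\beta)R+(4\gamma-4\rho gr-z\rho r^2)U\,.
\end{aligned}
\end{equation}
This is the equation of the purely radial oscillations. Its exponents at the
center are $1$ and $-2$. The construction of Lemma~\ref{lem:reg} gives a
solution $(U_1,R_1)$ with odd exponents and a solution $(U_{-2},R_{-2})$ with
even exponents, where
\[
(U_1,R_1)\sim r\,\bigl(1,3\lambda(0)+2\mu(0)\bigr)\,,\qquad
(U_{-2},R_{-2})\sim r^{-2}\bigl(1,-4\mu(0)\bigr)\,.
\]
We set
\[
P_1(z)=R_1(1,z)\,,\qquad P_{-2}(z)=R_{-2}(1,z)\,.
\]
The zeros of $P_1$ are the eigenvalues of $H$ on radial fields. The corresponding
functions $U_1$ form an orthogonal basis of $L^2(\rho r^2dr)$.

\begin{prop}\label{prop:fact}
There are nonzero constants $C_0$ and $C_{-1}$ such that, for all $z\in\C$,
\[
D_S(0,z)=C_0\,P_1(z)\,D_T(-1,z)\,,\qquad
D_S(-1,z)=C_{-1}\,P_{-2}(z)\,D_T(0,z)\,.
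\]
\end{prop}

\begin{proof}
When $L=0$, the system \eqref{eq:S} is triangular with respect to the ordered
groups $Q$, $(U,R)$, $F$, $(V,S)$. The first nonvanishing group of a solution
solves its own homogeneous equation. These four equations are $\dot Q=-2Q$, the
system \eqref{eq:P}, $\dot F=-F$, and the system \eqref{eq:T} with $L=0$. Their
solutions, sorted by the parity of the exponents, are spanned by
\[
\begin{array}{c|cccc}
&Q&(U,R)&F&(V,S)\\\hline
\text{odd}&0&(U_1,R_1)&r^{-1}&(W_{-1},T_{-1})\\
\text{even}&r^{-2}&(U_{-2},R_{-2})&0&(W_0,T_0)
\end{array}
\]
By \eqref{eq:exp}, $\mathcal R(0,z)$ consists of the odd solutions and
$\mathcal R(-1,z)$ of the even ones. Both spaces have dimension three. So each
has a basis whose first nonvanishing groups are the three nonzero entries of the
corresponding row.

For $\ell=0$, we have $Q=0$ on $\mathcal R(0,z)$, and the boundary forms are $R$,
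$F$, $S$. For $\ell=-1$ they are $Q$, $R$, $S$. In the above bases the boundary
matrices are triangular. Their determinants are, up to sign,
$P_1(z)D_T(-1,z)$ and $P_{-2}(z)D_T(0,z)$.

It remains to compare the exterior product of each basis with $\Xi$. For
$\ell=0$, its $(U,F,V)$ component is $U_1r^{-1}W_{-1}\sim r^{-1}=r^{\sigma(0)}$.
For $\ell=-1$, its $(Q,U,V)$ component is
$r^{-2}U_{-2}W_0\sim r^{-4}=r^{\sigma(-1)}$. By \eqref{eq:Xi}, the factor of
proportionality with $\Xi$ is nonzero and independent of $z$.
\end{proof}

\subsection{Norming constants}

Let $(y,t)$ and $(\hat y,\hat t)$ solve \eqref{eq:T}, or \eqref{eq:P}, with
parameters $z$ and $\hat z$. Both systems have trace $-1$, and
\begin{equation}\label{eq:green}
\frac{d}{dr}\bigl[r(y\hat t-\hat yt)\bigr]=(z-\hat z)\rho r^2y\hat y\,.
\end{equation}
Taking $z=\hat z$ and letting $r\to0$, we obtain
\begin{equation}\label{eq:wr}
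\begin{aligned}
r(W_\ell T_{-\ell-1}-W_{-\ell-1}T_\ell)&=-(2\ell+1)\mu(0)\,,\\
r(U_1R_{-2}-U_{-2}R_1)&=-3\beta(0)\,.
\end{aligned}
\end{equation}
Now let both solutions in \eqref{eq:green} be $(W_\ell,T_\ell)$, for an integer
$\ell\geq-1$, or let both be $(U_1,R_1)$. Their leading terms agree, so the
bracket vanishes at $r=0$. Letting $\hat z\to z\in\R$ gives
\[
\|y\|^2=t(1)\,\partial_zy(1)-y(1)\,\partial_zt(1)\,.
\]
Hence $P_1$ and the functions $D_T(\ell,\cdot)$, $\ell\geq-1$, do not vanish
identically. Combining this formula with \eqref{eq:wr}, we find
\begin{align}
\frac{W_\ell(1,z)^2}{\|W_\ell(\cdot,z)\|^2}
&=\frac{(2\ell+1)\mu(0)}{D_T(-\ell-1,z)\,\partial_zD_T(\ell,z)}
&&\text{if }\ell\geq2,\ D_T(\ell,z)=0\,,\label{eq:normT}\\
\|U_1(\cdot,z)\|^2&=\frac{3\beta(0)\,P_1'(z)}{P_{-2}(z)}
&&\text{if }P_1(z)=0\,.\label{eq:normP}
\end{align}
The denominators are nonzero. In particular, $P_{-2}$ and $D_T(-\ell-1,\cdot)$,
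$\ell\geq2$, do not vanish identically. By Proposition~\ref{prop:fact}, neither
do $D_S(0,\cdot)$ and $D_S(-1,\cdot)$.

\section{Interpolation in the angular momentum}

In this section $D$ stands for $D_T$ or $D_S$.

\subsection{Estimates on the characteristic functions}

For large $\ell$ the leading part of \eqref{eq:S} has Jordan blocks. The
following elementary estimate deals with them.

\begin{lemma}\label{lem:schur}
Let $M$ be a $\nu\times\nu$ matrix with $\|M\|\leq K$ and spectrum in
$\{\re\zeta\leq0\}$. Let $0<\delta\leq1$, and let $\|M_1(s)\|\leq K\delta^\nu$ on
an interval of length $h$. Then the forward propagator of $\dot X=(M+M_1)X$
across this interval has norm at most $\delta^{1-\nu}e^{C_\nu K\delta h}$. In
particular, $\|e^{hM}\|\leq C_\nu'(1+Kh)^{\nu-1}$.
\end{lemma}

\begin{proof}
Make $M$ upper triangular in an orthonormal basis, and conjugate by
$\operatorname{diag}(1,\delta,\dots,\delta^{\nu-1})$. The off-diagonal part of
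$M$ and the matrix $M_1$ become $O(K\delta)$, while the diagonal part is
dissipative. Gronwall's lemma gives the first bound. For the second, take
$M_1=0$ and $\delta=(1+Kh)^{-1}$.
\end{proof}

\begin{lemma}\label{lem:growth}
The function $D$ extends holomorphically to $\{\re\ell>1\}\times\C$.
\begin{enumerate}
\item[(i)] For fixed $\ell$ with $\re\ell\geq2$, the function $D(\ell,\cdot)$
has order at most $1/2$.
\item[(ii)] For fixed $z$ and every $\varepsilon>0$, we have
$|D(\ell,z)|\leq C_\varepsilon e^{\varepsilon|\ell|}$ on $\{\re\ell\geq2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A^\wedge$ be the derivation induced by $A$ on $\Lambda^d\C^{2d}$, a space of
dimension $\nu$. The function $\Theta=e^{-\sigma s}\Xi$ solves
$\dot\Theta=(A^\wedge-\sigma)\Theta$ and tends to $\Xi_0$ as $s\to-\infty$. Put
$M=A_0^\wedge-\sigma$. Then $M\Xi_0=0$. For $\re\ell>1$, the eigenvalue $0$ of
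$M$ is simple and the other eigenvalues have negative real part. So $e^{hM}$ is
bounded for $h\geq0$, and
\begin{equation}\label{eq:volterra}
\Theta(s)=\Xi_0+\int_{-\infty}^se^{(s-s')M}(A^\wedge-A_0^\wedge)(s')\,\Theta(s')\,ds'\,.
\end{equation}
This equation has a unique bounded solution, which is holomorphic on
$\{\re\ell>1\}\times\C$. Since $D$ is a linear function of $\Theta(0)$ with
coefficients polynomial in $\ell$, we obtain the extension.

\medskip\noindent
\textbf{Proof of (i).}
We have $A-A_0=O((1+|z|)e^{2s})$. Hence \eqref{eq:volterra} gives
$|\Theta|\leq2|\Xi_0|$ for $s\leq-C-\frac12\log(1+|z|)$. On the remaining
interval, divide $R$, $S$ and $T$ by $(1+|z|)^{1/2}$. The matrix of the system
becomes $O((1+|z|)^{1/2})$. Therefore
$\log|D|\leq C|z|^{1/2}\log|z|$ for large $|z|$.

\medskip\noindent
\textbf{Proof of (ii).}
We may assume that $|\ell|$ is large. We use the unknowns $(W,T/\ell)$ if $d=1$,
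and $(U,\ell V,R/\ell,S,\ell F,Q)$ if $d=3$. This change costs only a power of
$|\ell|$. Inspection of \eqref{eq:T} and \eqref{eq:S} shows that, uniformly for
$s\leq0$,
\[
A=\ell\,\mathbb A(s)+O(1)\,,\qquad A-A_0=O(|\ell|e^{2s})\,.
\]
Here $\mathbb A(s)$ is bounded, piecewise smooth and independent of $\ell$. It is
the limit of $A_0/\ell$, computed with the values of $\rho,\lambda,\mu$ at the
point $s$. By \eqref{eq:exp}, its eigenvalues are $1$ and $-1$, each with
multiplicity $d$. Thus the spectrum of $\ell(\mathbb A^\wedge(s)-d)$ lies in
$\{\re\zeta\leq0\}$. We apply Lemma~\ref{lem:schur} with $K=C|\ell|$ in three
regions.

First, the last bound of that lemma shows that the integral operator in
\eqref{eq:volterra} has norm at most $C|\ell|^\nu e^{-2J}$ on
$L^\infty(-\infty,-J)$. So $|\Theta(-J)|\leq2|\Xi_0|$ for an integer
$J=O(\log|\ell|)$.

Next, fix an integer $j_0$. On $[-j-1,-j]$, with $j_0\leq j<J$, we use the matrix
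$M$ and $\delta=e^{-2j/\nu}$. The propagator from $-J$ to $-j_0$ has norm at most
\[
\exp\Bigl(CJ^2+C|\ell|\sum_{j\geq j_0}e^{-2j/\nu}\Bigr)\,.
\]
For $j_0$ large enough, this is $O(e^{\varepsilon|\ell|/3})$.

Finally, choose $\delta$ so small that $C_\nu K\delta j_0\leq\varepsilon|\ell|/3$.
Cut $[-j_0,0]$ into finitely many intervals, independent of $\ell$, on which the
oscillation of $\mathbb A$ is small compared with $\delta^\nu$. On each of them
we freeze $\ell(\mathbb A^\wedge-d)$ at one point. For large $|\ell|$ the
remainder has norm at most $K\delta^\nu$. So the propagator across $[-j_0,0]$ is
$O(e^{\varepsilon|\ell|/3})$ as well. Since $\Xi_0$ is a polynomial, (ii) follows.
\end{proof}

\subsection{Application of Carlson's theorem}

Carlson's theorem \cite[Chapter~9]{Boas} states that a function holomorphic on
$\{\re\ell\geq0\}$, bounded by $Ce^{c|\ell|}$ with $c<\pi$, and vanishing at the
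nonnegative integers, is identically zero.

\begin{prop}\label{prop:interp}
Assume \eqref{eq:hyp}. Then for every $\ell\in\Z$, including negative $\ell$, the
functions $D(\ell,\cdot)$ and $\tilde D(\ell,\cdot)$ are linearly dependent.
\end{prop}

\begin{proof}
We may assume that $\ell_0$ is an integer and $\ell_0\geq2$. For an integer
$\ell\geq\ell_0$, the two functions have the same zeros by Lemma~\ref{lem:zeros},
and they have order less than one. By Hadamard's theorem they are proportional.
Hence, for fixed $z$ and $\hat z$, the function
\[
\ell\longmapsto D(\ell,z)\tilde D(\ell,\hat z)-D(\ell,\hat z)\tilde D(\ell,z)
\]
vanishes at these integers. By Lemma~\ref{lem:growth} and Carlson's theorem, it
vanishes for $\re\ell\geq\ell_0$. It is holomorphic on the connected set
$\Omega$, which contains $\Z$, so it vanishes there.
\end{proof}

\section{Recovery of the density and the shear modulus}

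\begin{prop}\label{prop:rhomu}
Under the assumptions of Theorem~\ref{thm:main}, $\rho=\tilde\rho$ and
$\mu=\tilde\mu$.
\end{prop}

\subsection{A local uniqueness lemma}

We use Simon's local Borg--Marchenko theorem \cite[Theorem~1.2]{Simon} in the
following form. Let $\mathcal V$ be a bounded real potential on $(0,\infty)$.
For large $\tau$, let $v_0$ be the decaying solution of
$-v_{xx}+\mathcal Vv=-\tau^2v$, and put $n_0(\tau)=-\partial_xv_0(0)/v_0(0)$. If
the functions $n_0$ of two such potentials differ by $O(e^{-2\eta\tau})$ as
$\tau\to+\infty$, then the potentials agree almost everywhere on $(0,\eta)$. We
also recall that $n_0=\tau+O(\tau^{-1})$.

Consider an equation
\begin{equation}\label{eq:SL}
-(py')'+qy=-\tau^2wy\,,\qquad p,w>0\,,
\end{equation}
with smooth real coefficients on a compact interval having $r_1$ as one of its
endpoints. We introduce the Liouville variables
\[
x=\Bigl|\int_{r_1}^r\sqrt{w/p}\Bigr|\in[0,\eta]\,,\qquad a=(pw)^{1/4}\,,\qquad
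\mathcal V=\frac qw+\frac{a_{xx}}a\,.
\]

\begin{lemma}\label{lem:BM}
For each large $\tau$, let $y$ be a nontrivial real solution of \eqref{eq:SL}
such that $yy_x\leq Cy^2$ at $x=\eta$, with $C$ independent of $\tau$. Then
\begin{equation}\label{eq:N}
N(\tau):=-\frac{a^2y_x}{y}\Big|_{x=0}=a(0)^2\tau+a(0)a_x(0)+O(\tau^{-1})\,.
\end{equation}
If two such equations have the same $N(\tau)$ for all large $\tau$, then they
have the same $a(0)$, the same $a_x(0)$, and the same function $\mathcal V(x)$
near $x=0$.
\end{lemma}

\begin{proof}
The function $v=ay$ solves $-v_{xx}+\mathcal Vv=-\tau^2v$, and
$N=a(0)^2n+a(0)a_x(0)$ with $n=-v_x(0)/v(0)$. We have
$v(0)=v(\eta)k_1-v_x(\eta)k_2$, where $k_1\sim e^{\eta\tau}/2$ and
$k_2\sim e^{\eta\tau}/(2\tau)$. Since $vv_x\leq C'v^2$ at $\eta$, it follows that
\[
|v(0)|\geq c\,e^{\eta\tau}\bigl(|v(\eta)|+|v_x(\eta)|/\tau\bigr)\,.
\]
Extend $\mathcal V$ by zero to the half-line. The decaying solution $v_0$
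satisfies the same inequality. Evaluating the Wronskian of $v$ and $v_0$ at $0$
and at $\eta$, we get $n-n_0=O(\tau e^{-2\eta\tau})$. This proves \eqref{eq:N}.
If $N=\tilde N$, then \eqref{eq:N} identifies $a(0)$ and $a_x(0)$. Hence
$n=\tilde n$, and Simon's theorem applies.
\end{proof}

\subsection{The toroidal Weyl functions}

Let $\ell\in\{2,3\}$ and $m_\ell(z)=W_\ell(1,z)/T_\ell(1,z)$. The function
$W_\ell/T_\ell(1,z)$ is the weak solution of the toroidal problem with unit
traction at the surface. Its eigenfunction expansion converges in the energy
norm, in which evaluation at $r=1$ is continuous. With $z_n=z^T_{\ell,n}$ and
\eqref{eq:normT}, we obtain
\begin{equation}\label{eq:m}
m_\ell(z)=\sum_{n\geq0}
\frac{(2\ell+1)\mu(0)}{D_T(-\ell-1,z_n)\,\partial_zD_T(\ell,z_n)}\,\frac1{z_n-z}\,.
\end{equation}
Proposition~\ref{prop:interp}, at $\ell$ and at $-\ell-1$, now shows that
$\tilde m_\ell=c_\ell m_\ell$ for some nonzero constant $c_\ell$.

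\medskip\noindent
For $z=-\tau^2$, the function $y=W_\ell/r$ solves \eqref{eq:SL} with
\[
p=\mu r^4\,,\qquad w=\rho r^4\,,\qquad q=(L-2)\mu r^2\,.
\]
Integrating from the center gives $pyy'=\int_0^r(py'^2+qy^2+\tau^2wy^2)>0$. So
Lemma~\ref{lem:BM} applies on a short interval to the left of any
$r_1\in(0,1]$, and
\[
N(\tau)=r_1^3\,T_\ell(r_1,-\tau^2)/W_\ell(r_1,-\tau^2)\,.
\]
At $r_1=1$, formula \eqref{eq:N} gives
$1/m_\ell(-\tau^2)\sim\tau\sqrt{\rho(1)\mu(1)}$. Therefore $c_2=c_3>0$.

\subsection{End of the proof of Proposition~\ref{prop:rhomu}}

Multiplying $\tilde\rho$ and $\tilde\mu$ by a common constant divides
$\tilde m_\ell$ by that constant. We choose it so that $\tilde m_\ell=m_\ell$ for
$\ell=2,3$. Let $r_1\in[0,1]$ be the smallest number such that
$(\rho,\mu)=(\tilde\rho,\tilde\mu)$ on $(r_1,1)$, and suppose that $r_1>0$. The
two systems \eqref{eq:T} coincide on $(r_1,1)$, so $N=\tilde N$ at $r_1$. By
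Lemma~\ref{lem:BM}, the functions
\[
\frac{a_{xx}}a+(L-2)\frac{\mu}{\rho r^2}\,,\qquad L=6,\,12\,,
\]
of the variable $x$ are the same for both models near $x=0$. Hence so are
$a_{xx}/a$ and $\mu/(\rho r^2)$. The Cauchy data of $a$ agree, so $a=\tilde a$.
Moreover $(\log r)_x=-\sqrt{\mu/(\rho r^2)}$, so $r(x)=\tilde r(x)$. Thus
$\mu/\rho$ and $\rho\mu=a^4/r^8$ agree on an interval to the left of $r_1$, a
contradiction.

The original pairs $(\rho,\mu)$ and $(\tilde\rho,\tilde\mu)$ are therefore
proportional. Since the masses are equal, they coincide. \qed

\section{Recovery of the second Lam\'e parameter}

The two models now have the same $\rho$, $\mu$, $g$ and $D_T$. By
Propositions~\ref{prop:fact} and~\ref{prop:interp},
\begin{equation}\label{eq:PP}
\tilde P_1=b_1P_1\,,\qquad \tilde P_{-2}=b_2P_{-2}
\end{equation}
for some nonzero constants $b_1,b_2$. We first show that $\lambda=\tilde\lambda$
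near the center. This forces $b_1=b_2$, and Lemma~\ref{lem:BM} then carries the
equality out to the surface.

\subsection{A neighborhood of the center}

The next lemma is the classical leading-order relation between eigenfrequencies
and wave speeds. We include a proof that needs no assumption on the rays.

\begin{lemma}\label{lem:weyl}
For $E>0$, let $\mathcal N_\ell(E)$ be the number of $n$ with
$z^S_{\ell,n}\leq E\ell^2$. Then
\[
\lim_{\ell\to\infty}\frac{\mathcal N_\ell(E)}{\ell}=\frac1\pi\int_{-\infty}^0
\Bigl[\Bigl(\frac{E\rho r^2}{\mu}-1\Bigr)_+^{1/2}
+\Bigl(\frac{E\rho r^2}{\beta}-1\Bigr)_+^{1/2}\Bigr]ds\,.
\]
\end{lemma}

\begin{proof}
Put $v=\sqrt L\,V$. The gravitational part of \eqref{eq:ES} is
$O(\ell)\|u\|_{L^2}^2$. It shifts $E$ by $O(1/\ell)$, and the claimed limit is
continuous in $E$, so we may drop it. Imposing $U=v=0$ at finitely many radii
changes $\mathcal N_\ell$ by $O(1)$, by the min--max principle. We impose this at
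a small radius $r_0$ and at the points of a fine partition of $[r_0,1]$ that
contains the interfaces.

On the ball $\{r<r_0\}$, Korn's inequality in $H^1_0$ bounds the energy from
below by $c\|\nabla u\|^2$, with $c$ independent of $r_0$. The Cartesian
components of $u$ are sums of harmonics of degrees $\ell\pm1$. Hence
$\|\nabla u\|^2\geq\ell(\ell-1)r_0^{-2}\|u\|^2$. For small $r_0$, this ball
contributes no eigenvalue below $E\ell^2$, and the integrand in the lemma
vanishes on it.

On a shell of length $h$ in the variable $s$, freeze $\rho,\lambda,\mu,r$ and
consider the forms
\[
r\int\bigl[\lambda(\dot U-\ell v)^2+2\mu\dot U^2+2\mu\ell^2v^2
+\mu(\dot v+\ell U)^2\bigr]ds\,,\qquad \rho r^3\int(U^2+v^2)\,ds\,.
\]
The symbol of the first integral has the eigenvalues $\mu(\xi^2+\ell^2)$ and
$\beta(\xi^2+\ell^2)$. Under Dirichlet conditions it therefore controls
$\int(\dot U^2+\dot v^2+\ell^2U^2+\ell^2v^2)\,ds$. Consequently the frozen forms
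differ from the true ones by a relative error $O(h)+O(1/\ell)$. Passing to
periodic conditions changes the count by $O(1)$. The periodic count is
$\ell h/\pi$ times the frozen integrand of the lemma, plus $O(1)$. We sum over
the shells, let $\ell\to\infty$, and then refine the partition.
\end{proof}

\noindent
Let $f=\rho r^2/\beta$, viewed as a function of $s<0$. Since $\rho$ and $\mu$ are
known, Lemma~\ref{lem:weyl} determines
\[
I(t)=\int_{-\infty}^0(f-t)_+^{1/2}ds\,,\qquad t>0\,.
\]
Abel's identity
\[
\int_t^\infty\frac{I(t')}{\sqrt{t'-t}}\,dt'=\frac\pi2\int_{-\infty}^0(f-t)_+\,ds
\]
then determines the measure of $\{s<0:f(s)>t\}$. Near $s=-\infty$, the function
$f$ is strictly increasing and has limit zero. Elsewhere it has a positive lower
bound. For small $t$, the above measure is therefore $-f^{-1}(t)$. We conclude
that
\begin{equation}\label{eq:center}
\lambda=\tilde\lambda\quad\text{on }(0,r_0)\,,\qquad\text{for some }r_0>0\,.
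\end{equation}

\subsection{Norming constants of the radial modes}

By \eqref{eq:center}, the solutions $(U_1,R_1)$ and $(U_{-2},R_{-2})$ are the
same for both models on $(0,r_0)$. By \eqref{eq:PP}, the radial eigenvalues
$z_n$ are the same, and \eqref{eq:normP} gives
\[
\|\tilde U_1(\cdot,z_n)\|^2=\frac{b_1}{b_2}\,\|U_1(\cdot,z_n)\|^2\,.
\]
Take a nonzero $\psi\in L^2(\rho r^2dr)$ supported in $(0,r_0)$. Parseval's
identity for the two models reads
\[
\|\psi\|^2=\sum_n\frac{|\langle\psi,\tilde U_1(\cdot,z_n)\rangle|^2}
{\|\tilde U_1(\cdot,z_n)\|^2}
=\frac{b_2}{b_1}\sum_n\frac{|\langle\psi,U_1(\cdot,z_n)\rangle|^2}
{\|U_1(\cdot,z_n)\|^2}=\frac{b_2}{b_1}\,\|\psi\|^2\,.
\]
Thus $b_1=b_2$. Now define
\[
(U,R)=P_{-2}(z)\,(U_1,R_1)-P_1(z)\,(U_{-2},R_{-2})\,.
\]
This solution of \eqref{eq:P} satisfies $R(1)=0$, and it is nontrivial by
\eqref{eq:wr}. Since $b_1=b_2$,
\begin{equation}\label{eq:chi}
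(\tilde U,\tilde R)=b_1\,(U,R)\quad\text{on }(0,r_0)\,,\qquad z\in\C\,.
\end{equation}

\subsection{End of the proof of Theorem~\ref{thm:main}}

Let $r_1\geq r_0$ be the largest number such that $\lambda=\tilde\lambda$ on
$(0,r_1)$, and suppose that $r_1<1$. Then \eqref{eq:chi} holds up to $r_1$. On a
short interval $[r_1,r_2]$ both models are smooth, with right-hand limits taken
at $r_1$. There, for $z=-\tau^2$, the function $y=r^2U$ solves \eqref{eq:SL} with
\[
p=\frac{\beta}{r^2}\,,\qquad w=\frac{\rho}{r^2}\,,\qquad
\frac qw=\vartheta(r):=\frac4r\Bigl(\frac{\mu'}{\rho}-g\Bigr)\,,
\]
and $py'=(R+4\mu U)/r$. The function $\vartheta$ is the same for both models.

Since $R(1)=0$, integration of \eqref{eq:P} gives
\[
-r_2U(r_2)R(r_2)=\int_{r_2}^1\Bigl[\lambda(\dot U+2U)^2+2\mu(\dot U^2+2U^2)
+\rho r^2\Bigl(\tau^2-\frac{4g}r\Bigr)U^2\Bigr]dr\,.
\]
The right-hand side is nonnegative for large $\tau$, because $\mu>0$ and
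$3\lambda+2\mu>0$. Hence $pyy'\leq4\mu y^2/r_2^3$ at $r_2$, and
Lemma~\ref{lem:BM} applies. Its function
\[
N(\tau)=-r_1^{-3}\Bigl(\frac{R(r_1)}{U(r_1)}+4\mu(r_1+)\Bigr)
\]
is the same for both models. So are $a(0)$, $a_x(0)$ and $\mathcal V(x)$ near
$x=0$.

Here $a=(\rho\beta)^{1/4}/r$ and $r_x=\sqrt{\beta/\rho}$. The pair $(a,r)$
therefore solves
\[
a_{xx}=\bigl(\mathcal V(x)-\vartheta(r)\bigr)a\,,\qquad
r_x=\frac{a^2r^2}{\rho(r)}\,,\qquad r(0)=r_1\,.
\]
The pair $(\tilde a,\tilde r)$ solves the same system with the same Cauchy data.
As $\rho$ and $\vartheta$ are smooth on $[r_1,r_2]$, the two solutions coincide
for small $x\geq0$. Thus $\beta=a^4r^4/\rho$ agrees with $\tilde\beta$ on an
interval to the right of $r_1$, a contradiction. So $r_1=1$ and
$\lambda=\tilde\lambda$. Together with Proposition~\ref{prop:rhomu}, this proves
Theorem~\ref{thm:main}. \qed

\subsection{Proof of Corollary~\ref{cor:rigid}}

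We check that each labelled eigenvalue is continuous in $t$. Let $t_j\to t$.
Along a subsequence, the coefficients converge boundedly and almost everywhere.
Then $\mathcal E_{t_j}(u)\to\mathcal E_t(u)$ for each fixed $u$. By Korn's
inequality, a normalized sequence $u_j$ of bounded energy has a subsequence that
converges weakly in $H^1$ and strongly in $L^2$. Along it, the norms and the
second integral in \eqref{eq:form} converge, and the first integral is lower
semicontinuous. The min--max principle on each toroidal or spheroidal space now
gives the continuity of $z^T_{\ell,n}(t)$ and $z^S_{\ell,n}(t)$.

These functions take their values in a fixed discrete set, so they are constant.
Theorem~\ref{thm:main} completes the proof. \qed

\begin{rem}
The radius must be prescribed: on the ball of radius $b$, the coefficients
$\rho(r/b)$, $b^2\lambda(r/b)$, $b^2\mu(r/b)$ give the same eigenvalues. When
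$G=0$ the mass must be prescribed too, since $\rho,\lambda,\mu$ can be multiplied
by a common constant.

The theorem does not cover bodies with a fluid layer, such as the Earth with its
outer core. In that case the toroidal modes of the mantle do not reach the
center, and their characteristic function depends on $\ell$ only through $L$.
The continuation to $-\ell-1$ then gives no new information about them, and that
case is left open.
\end{rem}

\end{document}
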